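\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PR}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hdg}{\operatorname{Hdg}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\cHom}{\mathcal{H}om}
\begin{document}
\title{Isogenies of abelian varieties and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two recent results on integral Hodge classes of complex abelian varieties point in opposite directions. Beckmann and de Gaay Fortman \cite{BF} proved the integral Hodge conjecture for one-cycles on products of Jacobians. They deduced that it holds on a dense countable union of subvarieties in each moduli space of polarized abelian varieties. Engel, de Gaay Fortman and Schreieder \cite{EFS} then showed that on a very general principally polarized abelian variety of dimension $g\ge4$ the conjecture fails in every codimension from $2$ to $g-1$. This leaves open whether the failure depends only on the isogeny class, or whether it can be removed by changing the lattice.

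We prove that for one-cycles it can always be removed: {\em every complex abelian variety is isogenous to one which satisfies the integral Hodge conjecture for one-cycles}. The degree of the isogeny is bounded in terms of the dimension (theorem~\ref{T2}). If the Hodge ring is generated by a polarization, as it is in the very general case, then the same holds for cycles of all dimensions at once. In fact we give, for every $g$, explicit types of polarization for which all minimal cohomology classes are algebraic on the entire moduli space (theorem~\ref{T1}).

For $g\le3$ no isogeny is needed, by a theorem of Grabowski \cite{Gr}. A general fourfold of type $(1,2,2,2)$ is the Prym variety of a ramified double cover \cite{BCV}, and this provides a curve of minimal class on its dual. For $g\ge5$ we know of no earlier example of a type whose very general member satisfies the conjecture, even for one-cycles. For an arbitrary abelian variety it was shown in \cite{BF} that $(2g-2)!$ times every integral Hodge class of degree $2g-2$ is algebraic.

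Our cycles are direct images of products of Chern classes on a tower of Severi--Brauer varieties. Each step of the tower splits a Brauer class, and so produces a divisor class which does not exist on the abelian variety. Multiplying these different divisor classes avoids the factor $k!$ which occurs in the $k$-th power of a single one. The bundles in the tower are the flat projective bundles known from \cite{EN,Br}. The observation that Severi--Brauer varieties of decomposable algebras can carry additional cycles is due to Karpenko (see \cite{K}).

Section~\ref{S2} recalls the minimal classes and their behaviour under isogenies. The cycles are constructed in section~\ref{S3}, on an arbitrary smooth projective variety. In section~\ref{S4} we describe lattices to which the construction applies, and show how to adapt one lattice to a whole set of generators of the curve classes. The theorems are stated and proved in section~\ref{S5}.

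\section{Preliminaries on minimal classes}\label{S2}

All varieties are defined over $\C$, and $p$ always denotes a prime number.

\subsection{Algebraic classes modulo $p$}

For a smooth projective variety $X$ let
$$
\Alg^{2k}(X)\subset\Hdg^{2k}(X)\subset H^{2k}(X,\Z)
$$
be the group of classes of algebraic cycles with integral coefficients and the group of integral Hodge classes. We say that $X$ satisfies the integral Hodge conjecture in degree $2k$ if these two groups coincide. For $k=\dim X-1$ this is the conjecture for one-cycles.

\begin{dfn}
A class in $H^{2k}(X,\Z)$ is {\em algebraic modulo $p$} if it lies in $\Alg^{2k}(X)+pH^{2k}(X,\Z)$.
\end{dfn}

This property is preserved by sums and cup products, and by inverse and direct images under morphisms of smooth projective varieties.

\begin{lem}\label{nak}
Suppose that for every $p$ the group $\Hdg^{2k}(X)/p\Hdg^{2k}(X)$ is generated by Hodge classes which are algebraic modulo $p$. Then $X$ satisfies the integral Hodge conjecture in degree $2k$.
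\end{lem}

\begin{proof}
If $\alpha=a+p\delta$ with $\alpha$ a Hodge class and $a$ algebraic, then $\delta$ is a Hodge class. Hence the finitely generated group $Z=\Hdg^{2k}(X)/\Alg^{2k}(X)$ satisfies $Z=pZ$ for every $p$, and so $Z=0$.
\end{proof}

\subsection{Change of type}

A {\em type} is a sequence $D=(d_1,\ldots,d_g)$ of positive integers with $d_i\mid d_{i+1}$. Let $A$ be an abelian variety of dimension $g$, and let $\ell\in\NS(A)\subset\bigwedge^2H^1(A,\Z)$ be non-degenerate. It will be important that $\ell$ is not required to be ample. There is a unique type $D$, the type of $\ell$, such that
$$
\ell=\sum_{i=1}^g d_i\,x_iy_i
$$
for some basis $x_1,y_1,\ldots,x_g,y_g$ of $H^1(A,\Z)$. For $0\le k\le g$ the {\em minimal class}
\begin{equation}\label{gamma}
\gamma_k(\ell)=\frac{\ell^k}{k!\,d_1\cdots d_k}
=\sum_{i_1<\cdots<i_k}\frac{d_{i_1}\cdots d_{i_k}}{d_1\cdots d_k}\;
x_{i_1}y_{i_1}\cdots x_{i_k}y_{i_k}
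\end{equation}
is an indivisible element of $\Hdg^{2k}(A)$.

Every lattice $H'\subset H^1(A,\Q)$ is a polarizable Hodge structure of weight~$1$, and hence is the first cohomology group of an abelian variety $A'$. We identify the rational cohomology rings of $A$ and $A'$. An inclusion $H'\subset H''$ of lattices corresponds to an isogeny $A''\to A'$ of degree $[H'':H']$.

\begin{lem}\label{change}
Let $\ell$ be of type $D$ and let $1\le k\le g$. Let $D'$ be a second type such that
$$
\frac{d'_k}{d'_i}\ \Big|\ \frac{d_k}{d_i}\quad(i\le k),\qquad\qquad
\frac{d'_i}{d'_k}\ \Big|\ \frac{d_i}{d_k}\quad(i>k).
$$
Then there are isogenies $f\colon A''\to A'$ and $h\colon A''\to A$, and a class $\ell'\in\NS(A')$ of type $D'$, such that $h_*f^*\gamma_k(\ell')=\gamma_k(\ell)$.
\end{lem}

\begin{proof}
Put $u=d_k/d'_k$ and $r_i=d_i/(ud'_i)$. By assumption $1/r_i$ is an integer for $i\le k$, and $r_i$ is an integer for $i>k$. Let $H=H^1(A,\Z)$, let $H'$ be the lattice spanned by the $r_ix_i$ and the $y_i$, and let $H''=H+H'$. The inclusions of $H'$ and $H$ in $H''$ define $f$ and $h$, and $\deg h=(r_1\cdots r_k)^{-1}$. The Hodge class
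$$
\ell'=\ell/u=\sum_i d'_i\,(r_ix_i)\,y_i
$$
is integral on $A'$ and has type $D'$. In rational cohomology $\gamma_k(\ell')=r_1\cdots r_k\,\gamma_k(\ell)$. The claim follows because $h_*h^*$ is multiplication by $\deg h$.
\end{proof}

The choice $D'=(1,\ldots,1)$ is always allowed, and then $k!\,\gamma_k(\ell')=(\ell')^k$. This gives the following standard fact.

\begin{cor}\label{fact}
The class $k!\,\gamma_k(\ell)$ is algebraic. In particular $\gamma_k(\ell)$ is algebraic modulo every prime $p>k$.
\end{cor}

\section{Cycles on Severi--Brauer varieties}\label{S3}

In this section $X$ is any smooth projective variety. We show that a suitable congruence in $H^2(X,\Z)$ forces a product of $2k$ classes of degree one to be algebraic modulo $p$.

\subsection{The class of a projective bundle}

Let $\rho\colon P\to X$ be a holomorphic $\PR^{n-1}$-bundle. Its relative anticanonical bundle is relatively ample, so $P$ is again a smooth projective variety. Choose a trivializing cover $\{U_i\}$ of $X$ whose non-empty finite intersections are contractible. Lift the transition functions to holomorphic maps $g_{ij}\colon U_i\cap U_j\to\operatorname{SL}(n,\C)$ with $g_{ji}=g_{ij}^{-1}$. Then
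\begin{equation}\label{cocycle}
g_{ij}\,g_{jk}\,g_{ki}=\exp(2\pi\sqrt{-1}\,w_{ijk}/n)
\end{equation}
for a cocycle $(w_{ijk})$ with values in $\Z/n$. Its class
$$
w(P)\in H^2(X,\Z/n)
$$
depends only on the underlying topological $\operatorname{PGL}(n,\C)$-bundle and commutes with pull back.

\begin{lem}\label{flat}
Let $x_1,y_1,\ldots,x_r,y_r\in H^1(X,\Z)$ and let $n=m_1\cdots m_r$. Then there is a holomorphic $\PR^{n-1}$-bundle $P\to X$ with
$$
w(P)\equiv\sum_{i=1}^r\frac{n}{m_i}\,x_iy_i\pmod n .
$$
\end{lem}

\begin{proof}
Put $\varepsilon_i=\exp(2\pi\sqrt{-1}/m_i)$. On $\C^{m_i}$ consider the matrix $\operatorname{diag}(1,\varepsilon_i,\ldots,\varepsilon_i^{m_i-1})$ and the cyclic permutation matrix. Their commutator is the scalar $\varepsilon_i^{\pm1}$. Let this pair act on the $i$-th factor of $\C^n=\C^{m_1}\otimes\cdots\otimes\C^{m_r}$. Matrices from different pairs commute. We thus obtain a homomorphism $\Z^{2r}\to\operatorname{PGL}(n,\C)$, and hence a flat projective bundle on the torus $T=\R^{2r}/\Z^{2r}$.

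The class $w$ of this bundle is determined by its values on the coordinate $2$-tori of $T$. On such a torus $\exp(2\pi\sqrt{-1}\,w/n)$ is the commutator of the two holonomy matrices, or its inverse. Ordering each pair suitably, we therefore get the value $n/m_i$ on the torus belonging to the $i$-th pair, and $0$ on all other coordinate $2$-tori.

Now choose a continuous map $X\to T$ under which the standard basis of $H^1(T,\Z)$ pulls back to $x_1,y_1,\ldots,x_r,y_r$. The pull back of our bundle has locally constant transition functions. Hence it is holomorphic, and it has the required class.
\end{proof}

The next lemma provides one step of the tower.

\begin{lem}\label{step}
Let $\rho\colon P\to X$ and $Q\to X$ be $\PR^{n-1}$-bundles, $n\ge2$, and let $M$ be a line bundle on $X$ with
$$
w(P)-w(Q)\equiv c_1(M)\pmod n .
$$

\noindent{\rm(i)} There is an algebraic class $z\in H^{2n}(P,\Z)$ with $\rho_*z=c_1(M)$.

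\noindent{\rm(ii)} Suppose that $w(P)\equiv(n/m)\beta\pmod n$, where $m\mid n$ and $\beta\in H^2(X,\Z)$. Then there is a line bundle $M'$ on $P$ with $c_1(M')\equiv\rho^*\beta\pmod m$.
\end{lem}

The proof is postponed to \ref{S33}.

\subsection{Products of classes of degree one}

For $k\ge1$ we use the sequence
\begin{equation}\label{b}
(b_1,\ldots,b_k)=(2^{k-2},\ldots,4,2,1,1),
\end{equation}
that is, $b_k=1$ and $b_j=2^{k-1-j}$ for $j<k$. If $k\ge2$, then $b_1=b_2+\cdots+b_k$, and $(b_2,\ldots,b_k)$ is the sequence belonging to $k-1$.

\begin{pro}\label{core}
Let $x_1,y_1,\ldots,x_k,y_k\in H^1(X,\Z)$. Suppose that there is a line bundle $M$ on $X$ with
\begin{equation}\label{cong}
c_1(M)\equiv\sum_{i=1}^k p^{\,b_1-b_i}\,x_iy_i\pmod{p^{b_1}} .
\end{equation}
Then $x_1y_1\cdots x_ky_k$ is algebraic modulo $p$.
\end{pro}

\begin{proof}
We use induction on $k$, for all $X$ simultaneously. For $k=1$ the assertion is the hypothesis. Let $k\ge2$, write $\omega_i=x_iy_i$, and put
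$$
n=p^{b_1},\qquad m=p^{b_2},\qquad \beta=\sum_{i=2}^k p^{\,b_2-b_i}\omega_i .
$$
Since $n=p^{b_2}\cdots p^{b_k}$, lemma~\ref{flat} gives a $\PR^{n-1}$-bundle $\rho\colon P\to X$ with
$$
w(P)\equiv\sum_{i=2}^k p^{\,b_1-b_i}\omega_i=\frac nm\,\beta\pmod n .
$$
The same lemma, applied to the single pair $-x_1,y_1$, gives a $\PR^{n-1}$-bundle $Q$ with $w(Q)\equiv-\omega_1$. By (\ref{cong}) we have $w(P)-w(Q)\equiv c_1(M)$. Let $z$ and $M'$ be as in lemma~\ref{step}.

The congruence $c_1(M')\equiv\rho^*\beta\pmod m$ is the hypothesis of the proposition for the variety $P$ and the $k-1$ pairs $\rho^*x_i,\rho^*y_i$ with $i\ge2$. Hence $\rho^*(\omega_2\cdots\omega_k)$ is algebraic modulo $p$, and so is
$$
\rho_*\bigl(z\cdot\rho^*(\omega_2\cdots\omega_k)\bigr)=c_1(M)\,\omega_2\cdots\omega_k .
$$
A class in $H^1(X,\Z)$ is pulled back from a circle, and therefore has square zero. Thus $\omega_i^2=0$, and (\ref{cong}) shows that the right hand side is congruent to $\omega_1\omega_2\cdots\omega_k$ modulo $p$.
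\end{proof}

\subsection{Proof of lemma~\ref{step}}\label{S33}

Choose lifts $g_{ij}$ for $P$ and $g'_{ij}$ for $Q$ on a common cover, with cocycles $w_{ijk}$ and $w'_{ijk}$ as in (\ref{cocycle}). Write the transition functions of $M$ as $\exp(2\pi\sqrt{-1}\,f_{ij})$ with $f_{ji}=-f_{ij}$. The integers $c_{ijk}=f_{ij}+f_{jk}+f_{ki}$ represent $c_1(M)$. By hypothesis we can add integers to the $f_{ij}$ in such a way that $c_{ijk}+w'_{ijk}\equiv w_{ijk}\pmod n$. Then the matrices
$$
h_{ij}=\exp(2\pi\sqrt{-1}\,f_{ij}/n)\,g'_{ij}
$$
satisfy
$$
h_{ij}h_{jk}h_{ki}=g_{ij}g_{jk}g_{ki}=:\zeta_{ijk},
$$
and their determinants are the transition functions of $M$.

On $\rho^{-1}(U_i)=U_i\times\PR^{n-1}$ let $S_i\subset\cO^n$ be the tautological line bundle. The matrix $g_{ij}$ induces an isomorphism $S_j\to S_i$. On a triple intersection the composite of three such isomorphisms is the scalar $\zeta_{ijk}$.

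\medskip\noindent(i) In the maps $\varphi\mapsto h_{ij}\,\varphi\,g_{ij}^{-1}$ the scalars $\zeta_{ijk}$ cancel. These maps therefore glue the sheaves $\cHom(S_i,\cO^n)$ to a vector bundle $G$ of rank $n$ on $P$. In the same way the maps $\varphi\mapsto g_{ij}\,\varphi\,g_{ij}^{-1}$ define a vector bundle $G_0$, and
$$
\det G\cong\det G_0\otimes\rho^*M .
$$
Since $P$ is projective, $G$ is an algebraic vector bundle. We put $z=c_n(G)$.

To compute $\rho_*z$, let $\pi_1,\pi_2\colon P\times_XP\to P$ be the projections. Through $\pi_1$ the fibre product is the bundle of lines in $G_0$. Its tautological line bundle $\cO(-1)$ is given locally by $\cHom(\pi_1^*S_i,\pi_2^*S_i)$. Hence $\pi_2^*G\cong\pi_1^*G\otimes\cO(1)$. For $\xi=c_1(\cO(1))$ we have
$$
\pi_{1*}\xi^j=0\quad(j<n-1),\qquad \pi_{1*}\xi^{n-1}=1,\qquad \pi_{1*}\xi^n=-c_1(G_0).
$$
Base change now gives
$$
\rho^*\rho_*z=\pi_{1*}\pi_2^*z
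=\pi_{1*}\sum_{j=0}^n\pi_1^*c_j(G)\,\xi^{n-j}
=c_1(G)-c_1(G_0)=\rho^*c_1(M).
$$
The fibres of $\rho$ are connected and simply connected, so $\rho^*$ is injective on $H^2(X,\Z)$ by the Leray spectral sequence. Hence $\rho_*z=c_1(M)$.

\medskip\noindent(ii) Pass to a refinement of $\{\rho^{-1}(U_i)\}$ on which the $S_i$ are trivial. The isomorphisms $S_j\to S_i$ then form a $1$-cochain with values in $\cO_P^*$ whose coboundary is $(\zeta_{ijk})$. So the class of $(\zeta_{ijk})$ in $H^2(P,\cO_P^*)$ vanishes. Since $w(P)\equiv(n/m)\beta$, this class is the image of $\rho^*\beta\bmod m$ under the inclusion $\Z/m\cong\mu_m\subset\cO_P^*$. The claim follows from the exact Kummer sequence
$$
\Pic(P)\xrightarrow{\ c_1\ }H^2(P,\Z/m)\longrightarrow H^2(P,\cO_P^*).
$$
\hfill$\Box$

\begin{rem}
The matrices $g_{ij}$ and $h_{ij}$ define twisted vector bundles $E$ and $F$ of the same rank and with the same twist. A homomorphism $E\to F$ gives a section of $G$, whose zero locus lies over the locus where the determinant vanishes. Thus (i) is a twisted form of the usual formula for the class of a determinantal divisor. The identity $b_1=b_2+\cdots+b_k$ is what makes the two ranks equal.
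\end{rem}

\section{Variation of the lattice}\label{S4}

We return to abelian varieties. Throughout this section $g\ge4$ is fixed, and we put
\begin{equation}\label{const}
s=\left\lceil\frac{2^{g-3}-1}{g-2}\right\rceil,\qquad
q=\prod_{p<g}p,\qquad N_g=q^{\,s}.
\end{equation}
For example $N_4=N_5=6$ and $N_6=900$.

\subsection{Steep types}

\begin{pro}\label{crit}
Let $B$ be an abelian variety of dimension $r$, let $\ell\in\NS(B)$ be non-degenerate of type $(d_1,\ldots,d_r)$, and let $1\le k<r$. With $b_j$ as in {\rm(\ref{b})}, suppose that
$$
p\ \Big|\ \frac{d_{k+1}}{d_k}\qquad\text{and}\qquad
p^{\,b_j-1}\ \Big|\ \frac{d_k}{d_j}\quad(1\le j<k).
$$
Then $\gamma_k(\ell)$ is algebraic modulo $p$.
\end{pro}

\begin{proof}
Define a type $D'$ by $d'_i=p^{\,b_1-b_i}$ for $i\le k$ and $d'_i=p^{b_1}$ for $i>k$. Then $d'_k/d'_i=p^{\,b_i-1}$ for $i\le k$, and $d'_i/d'_k=p$ for $i>k$. By lemma~\ref{change} we may therefore assume that $\ell$ has type $D'$. In this case a line bundle with first Chern class $\ell$ satisfies (\ref{cong}). In (\ref{gamma}) every term with $i_k>k$ is divisible by $p$, so
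$$
\gamma_k(\ell)\equiv x_1y_1\cdots x_ky_k\pmod p .
$$
Now apply proposition~\ref{core}.
\end{proof}

\begin{dfn}
A type $(d_1,\ldots,d_r)$ with $r\le g$ is {\em steep at $p$} if $p^s$ divides $d_{i+1}/d_i$ for all $1\le i<r$.
\end{dfn}

\begin{cor}\label{steep}
Let $B$ be an abelian variety of dimension $r\le g$, and let $\ell\in\NS(B)$ be non-degenerate. Suppose that $p\ge g$, or that the type of $\ell$ is steep at $p$. Then $\gamma_k(\ell)$ is algebraic modulo $p$ for all $0\le k\le r$.
\end{cor}

\begin{proof}
We have $\gamma_0(\ell)=1$, and $\gamma_r(\ell)$ is the class of a point up to sign. Let $1\le k<r$. If $p\ge g$, then $p>k$ and corollary~\ref{fact} applies. Otherwise the type is steep at $p$. Since $s\ge1$, the prime $p$ divides $d_{k+1}/d_k$. For $1\le j<k$ put $a=k-j$, so that $1\le a\le g-2$. Then $p^{as}$ divides $d_k/d_j$. The quotient $(2^{a-1}-1)/a$ increases with $a$, and hence $as\ge2^{a-1}-1=b_j-1$. So proposition~\ref{crit} applies.
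\end{proof}

\subsection{Curve classes}

Let $A$ be an abelian variety of dimension $g$ and $\Lambda=H_1(A,\Z)$. Poincar\'e duality identifies $H^{2g-2}(A,\Z)$ with $\bigwedge^2\Lambda$. The Hodge classes are the elements which are fixed by the complex structure $J$ of $\Lambda_\R$. Every non-zero $c\in\bigwedge^2\Lambda$ can be written as
\begin{equation}\label{c}
c=\sum_{i=1}^r e_i\,u_i\wedge v_i ,
\end{equation}
where $u_1,v_1,\ldots,u_r,v_r$ are part of a basis of $\Lambda$ and $(e_1,\ldots,e_r)$ is a type. We call it the type of $c$. The product $e_1\cdots e_k$ is the greatest common divisor of the coordinates of $c^{\wedge k}/k!\in\bigwedge^{2k}\Lambda$. In particular $c$ is indivisible if and only if $e_1=1$.

The reduction of curve classes to minimal classes goes back to Grabowski \cite{Gr}. We need a version of it which keeps track of the type.

\begin{lem}\label{curve}
Let $c\in\bigwedge^2\Lambda$ be an indivisible Hodge class. If $p\ge g$, or if the type of $c$ is steep at $p$, then $c$ is algebraic modulo $p$.
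\end{lem}

\begin{proof}
Write $c$ as in (\ref{c}). The real span $W$ of the $u_i$ and $v_i$ is the smallest subspace of $\Lambda_\R$ with $c\in\bigwedge^2W$. Hence it is stable under $J$ and defines an abelian subvariety $\iota\colon B\hookrightarrow A$ of dimension $r$. The $u_i,v_i$ form a basis of $H_1(B,\Z)$. Let $x_i,y_i$ be the dual basis, and put
$$
\ell=\sum_{i=1}^r\frac{e_r}{e_i}\,x_iy_i .
$$
Up to a scalar, $\ell$ is the alternating form on $W$ which is inverse to $c$. It is therefore fixed by $J$, that is, $\ell\in\NS(B)$. Its type is $(1,e_r/e_{r-1},\ldots,e_r/e_1)$, and this is steep at $p$ if and only if $(e_1,\ldots,e_r)$ is. Since $e_1=1$, formula (\ref{gamma}) gives
$$
\gamma_{r-1}(\ell)=\sum_{i=1}^r e_i\prod_{j\ne i}x_jy_j .
$$
Hence $\iota_*\gamma_{r-1}(\ell)=\pm c$, and the lemma follows from corollary~\ref{steep}.
\end{proof}

\subsection{Circuits}

It is enough to apply lemma~\ref{curve} to a set of generators. We need generators whose directions stay fixed while the lattice varies.

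Fix a basis $\lambda_1,\ldots,\lambda_{2g}$ of $\Lambda$, and let $V\subset\bigwedge^2\Lambda_\Q$ be the space of rational Hodge classes. The {\em support} of an element of $V$ is the set of pairs $i<j$ for which its coefficient at $\lambda_i\wedge\lambda_j$ is non-zero. As in matroid theory, a non-zero element of $V$ with minimal support is called a {\em circuit}. Two circuits with the same support are proportional. So, up to scalars, there are at most $2^{g(2g-1)}$ circuits. The set of circuits does not change if the $\lambda_i$ are multiplied by non-zero rational numbers.

\begin{lem}\label{circ}
For every $p$ the group $\Hdg^{2g-2}(A)/p\Hdg^{2g-2}(A)$ is generated by the circuits which are indivisible elements of $\bigwedge^2\Lambda$.
\end{lem}

\begin{proof}
The sublattice $V_\Z=V\cap\bigwedge^2\Lambda=\Hdg^{2g-2}(A)$ is saturated. Hence the coordinate matrix of a basis of $V_\Z$ has a maximal minor which is prime to $p$. In other words, there is a set $\Sigma$ of pairs such that the projection
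$$
V_\Z\otimes\Z_{(p)}\longrightarrow\Z_{(p)}^{\,\Sigma}
$$
onto the corresponding coordinates is an isomorphism. Let $(c_\sigma)_{\sigma\in\Sigma}$ be the basis which is mapped to the standard basis. An element of $V$ whose support is contained in that of $c_\sigma$ has vanishing coordinates on $\Sigma\setminus\{\sigma\}$, and so it is proportional to $c_\sigma$. Thus $c_\sigma$ is a circuit. Its coordinates lie in $\Z_{(p)}$ and one of them equals $1$. Hence it becomes an indivisible element of $\bigwedge^2\Lambda$ after multiplication by a unit of $\Z_{(p)}$.
\end{proof}

\subsection{A 1-parameter family of lattices}

For an integer $t\ge0$ put
$$
\Lambda_t=\bigoplus_{i=1}^{2g}\Z\,q^{\,3^{i-1}t}\lambda_i ,\qquad A_t=\Lambda_\R/\Lambda_t ,
$$
with the complex structure $J$. The inclusion $\Lambda_t\subset\Lambda$ defines an isogeny
\begin{equation}\label{isog}
A_t\longrightarrow A\qquad\text{of degree}\quad q^{\,t(3^{2g}-1)/2}.
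\end{equation}
The space $V$ and its circuits are the same for all $A_t$. For a circuit $c$ let $c_t$ be the positive rational multiple of $c$ which is an indivisible element of $\bigwedge^2\Lambda_t$.

\begin{pro}\label{count}
Put $T_g=g^2s\,2^{2g^2+5g}$. For all but at most $T_g$ values of $t$ the variety $A_t$ satisfies the integral Hodge conjecture for one-cycles. The same statement holds for the dual varieties $\widehat{A_t}$.
\end{pro}

\begin{proof}
By lemmas~\ref{nak}, \ref{curve} and~\ref{circ}, applied to $A_t$, the conjecture holds as soon as the type of $c_t$ with respect to $\Lambda_t$ is steep at $p$ for every circuit $c$ and every $p<g$. We count the values of $t$ for which this fails.

Fix $c$ and $p<g$, and let $2r$ be the rank of $c$. Let $\nu$ be the $p$-adic valuation, so that $\nu(q)=1$. For $I\subset\{1,\ldots,2g\}$ let $\lambda_I$ be the exterior product of the $\lambda_i$ with $i\in I$, in increasing order, and put $m(I)=\sum_{i\in I}3^{i-1}$. For $0\le k\le r$ write
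$$
\frac{c^{\wedge k}}{k!}=\sum_{|I|=2k}a_I\lambda_I ,\qquad
\phi_k(t)=\min\bigl\{\nu(a_I)-t\,m(I)\ :\ |I|=2k,\ a_I\ne0\bigr\}.
$$
Let $c_t=\kappa c$, and let $(e_1,\ldots,e_r)$ be the type of $c_t$. Then $\nu(e_1\cdots e_k)=\phi_k(t)+k\,\nu(\kappa)$. Hence for $1\le k<r$
$$
\nu(e_{k+1}/e_k)=\phi_{k+1}(t)-2\phi_k(t)+\phi_{k-1}(t).
$$
For each $t$ the right hand side is the value of one of the affine functions
\begin{equation}\label{affine}
t\longmapsto \nu(a_I)-2\nu(a_{I'})+\nu(a_{I''})-t\,\bigl(m(I)-2m(I')+m(I'')\bigr),
\end{equation}
where $|I|=2k+2$, $|I'|=2k$, $|I''|=2k-2$ and $a_Ia_{I'}a_{I''}\ne0$. There are at most $2^{6g}$ such functions.

None of them is constant. Indeed, the digits of $m(I)+m(I'')$ in base $3$ are the sums of the digits of $m(I)$ and $m(I'')$. Since $I\ne I''$, one of these digits is $1$. But all digits of $2m(I')$ are $0$ or $2$.

It follows that each function (\ref{affine}) takes a value in $\{0,\ldots,s-1\}$ for at most $s$ integers $t$. There are at most $2^{g(2g-1)}$ choices for $c$ up to scalars, at most $g$ choices for $p$, and at most $g$ choices for $k$. So the number of exceptional values of $t$ is at most
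$$
2^{g(2g-1)}\cdot g^2\cdot2^{6g}\cdot s=T_g .
$$

The lattice $H_1(\widehat{A_t},\Z)$ is dual to $\Lambda_t$. It has the basis $q^{-3^{i-1}t}\lambda_i^*$, where $\lambda_1^*,\ldots,\lambda_{2g}^*$ is the dual basis of $H_1(\widehat A,\Z)$. The same argument therefore applies to $\widehat{A_t}$, with $t$ replaced by $-t$.
\end{proof}

\section{The conjecture up to isogeny}\label{S5}

We can now prove the results announced in the introduction. We say that the Hodge ring of $A$ is generated by a polarization $\ell$ if every rational Hodge class of degree $2k$ on $A$ is a multiple of $\ell^k$, for all $k$. By a theorem of Mattuck \cite{M} (see also \cite[\S17.4]{BL}) this is the case for a very general polarized abelian variety of any given type.

\begin{thm}\label{T1}
Let $g\ge4$ and let $N_g$ be as in {\rm(\ref{const})}.

\noindent{\rm(i)} Let $D=(d_1,\ldots,d_g)$ be a type such that $N_g$ divides $d_{i+1}/d_i$ for all $i<g$. Then on every polarized abelian variety $(A,\ell)$ of type $D$ all minimal classes
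$$
\frac{\ell^k}{k!\,d_1\cdots d_k}\qquad(0\le k\le g)
$$
are classes of algebraic cycles with integral coefficients. A very general polarized abelian variety of type $D$ satisfies the integral Hodge conjecture in all degrees.

\noindent{\rm(ii)} Let $A$ be an abelian variety of dimension $g$ whose Hodge ring is generated by a polarization of arbitrary type. Then there is an isogeny $A'\to A$ of degree $N_g^{\,g(g-1)/2}$ such that $A'$ satisfies the integral Hodge conjecture in all degrees.
\end{thm}

\begin{proof}
(i) The type $D$ is steep at every $p<g$. By corollary~\ref{steep} the classes $\gamma_k(\ell)$ are algebraic modulo every prime. If the Hodge ring of $A$ is generated by $\ell$, then $\Hdg^{2k}(A)=\Z\gamma_k(\ell)$. Lemma~\ref{nak} then shows that $A$ satisfies the integral Hodge conjecture in all degrees. This applies to the very general member.

For the other members we specialize. Every polarized abelian variety of type $D$ is a fibre of the universal family over an irreducible moduli space $\mathcal M$ with level structure. The components of the relative Hilbert scheme are countable in number and proper over $\mathcal M$. Hence the set of points of $\mathcal M$ at which $\gamma_k(\ell)$ is a difference of classes of effective cycles is a countable union of closed subvarieties. This set contains the very general point, so one of these subvarieties is all of $\mathcal M$.

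(ii) Write the polarization as $\ell=\sum d_ix_iy_i$. The lattice spanned by the $N_g^{1-i}x_i$ and the $y_i$ contains $H^1(A,\Z)$ with index $N_g^{\,g(g-1)/2}$. It defines an isogeny $A'\to A$ of this degree. The Hodge ring of $A'$ is generated by the pull back of $\ell$, which has type $(d_1,N_gd_2,\ldots,N_g^{g-1}d_g)$. Now apply (i).
\end{proof}

\begin{thm}\label{T2}
For every $g$ there is a positive integer $n_g$, all of whose prime factors are smaller than $g$, with the following property. For every complex abelian variety $A$ of dimension $g$ there is an isogeny $A'\to A$ of degree dividing $n_g$ such that both $A'$ and its dual satisfy the integral Hodge conjecture for one-cycles.
\end{thm}

\begin{proof}
For $g\le3$ we can take $n_g=1$, by the Lefschetz theorem on $(1,1)$-classes and by Grabowski's theorem that abelian threefolds satisfy the integral Hodge conjecture \cite{Gr}. Let $g\ge4$. By proposition~\ref{count} there is a $t\in\{0,1,\ldots,2T_g\}$ such that both $A_t$ and $\widehat{A_t}$ satisfy the conjecture for one-cycles. Put $A'=A_t$. By (\ref{isog}) the degree of $A'\to A$ divides
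$$
n_g=q^{\,T_g(3^{2g}-1)} .
$$
\end{proof}

\begin{rem}
The isogeny cannot be omitted. Let $(A,\ell)$ be a very general principally polarized abelian variety of dimension $g\ge4$. By \cite[theorem~1.1]{EFS} no odd multiple of $\gamma_k(\ell)$ is algebraic for $2\le k\le g-1$. If $h\colon A'\to A$ is as in theorem~\ref{T1}(ii) or theorem~\ref{T2}, then $h_*h^*\gamma_{g-1}(\ell)=(\deg h)\,\gamma_{g-1}(\ell)$ is algebraic. So $\deg h$ is necessarily even. We also see that the isogeny class of $A$ contains both a variety on which the conjecture fails in every degree $4,6,\ldots,2g-2$ and a variety on which it holds in all degrees.
\end{rem}

\begin{rem}
We do not claim that the constants $N_g$ and $n_g$ are optimal. For a single class $\gamma_k(\ell)$, corollary~\ref{fact} and proposition~\ref{crit} impose conditions only at the primes $p\le k$, and only on $d_1,\ldots,d_{k+1}$.
\end{rem}

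\begin{rem}
In the degrees $4\le2k\le2g-4$ we have not treated abelian varieties with Hodge classes other than the multiples of powers of one polarization. The proof of theorem~\ref{T2} uses that every indivisible Hodge class of degree $2g-2$ is a minimal class on an abelian subvariety, and this has no analogue in the middle degrees. We do not know whether every abelian variety which satisfies the rational Hodge conjecture is isogenous to one which satisfies the integral Hodge conjecture in all degrees.
\end{rem}

\end{document}
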